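\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ot}{\tilde O}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\lev}{\mathsf{lev}}
\newcommand{\scale}{\mathsf{scale}}
\newcommand{\home}{\mathsf{home}}
\newcommand{\core}{\mathsf{core}}
\newcommand{\List}{\mathsf{List}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\Sel}{\mathsf{Sel}}

\title{Vertex-Failure Distance Oracles and Labeling Schemes:\\
$O(k)$ Approximation in Near-Optimal Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

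\begin{abstract}
We study approximate distance queries in an undirected weighted graph in which
up to $f$ vertices fail.

For all $f,k\ge1$ we give a randomized oracle with approximation $O(k)$ and
space $\Ot(fn^{1+1/k})$. It is built in polynomial time, processes a failure
set in time $\Ot(f^5n^{1/k})$, and then answers each query in time $\Ot(f)$.
The best previous oracle, due to Long \cite{Lon26}, has the same time bounds,
approximation $O(k^6)$, and space $\Ot(f^2n^{1+1/k})$. The new tradeoff between
approximation and space is optimal up to the constant factor in the
approximation and polylogarithmic factors in the space.

We also give a distance labeling scheme with approximation $O(k)$ and label
size $\Ot(f^3n^{1/k})$. The previous bounds were $O(k^6)$ and
$f^3n^{1/k}\log^{O(k)}n$. Both of our results allow edge failures as well.

The construction uses no expander decomposition. It samples a hierarchy of
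vertices from a distribution found by multiplicative weights.
\end{abstract}

\section{Introduction}

A \emph{fault-tolerant distance oracle} preprocesses a graph so that distances
can be estimated quickly after at most $f$ vertices or edges are deleted.
Without failures, the benchmark is the oracle of Thorup and Zwick \cite{TZ05},
which has approximation $2k-1$ and space $O(kn^{1+1/k})$. The goal is to keep
this tradeoff under failures while paying only a polynomial in $f$.

\paragraph{Edge-Failure Distance Oracles.}
Chechik, Langberg, Peleg, and Roditty \cite{CLPR12} obtained approximation
$O(kf)$ in space $\Ot(fn^{1+1/k})$.\footnote{$\Ot(\cdot)$ hides factors
polylogarithmic in $n$.} Haeupler, Long, Roeyskoe, and Saranurak \cite{HLRS26}
gave a deterministic oracle whose approximation, $O(k^4)$, does not depend on
$f$. Its space is $\Ot(f^4n^{1+1/k})$ and its query time is $\Ot(f^5n^{1/k})$.

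\paragraph{Vertex-Failure Distance Oracles.}
The first oracles for many vertex failures, by Duan, Gu, and Ren \cite{DGR21},
need more than quadratic space. Long \cite{Lon26} reduced the space to
$\Ot(f^2n^{1+1/k})$, with approximation $O(k^6)$, or $O(k^5)$ after
exponential-time preprocessing. He identifies four factors of $k$ that appear
inherent to his method and asks whether any of them can be removed. If queries
may be slow, one can store a vertex-fault-tolerant spanner instead, which has
stretch $2k-1$ and $O(f^{1-1/k}n^{1+1/k})$ edges \cite{BDPV18,BP19}. This
leaves the following question.
\begin{center}
\emph{Can an oracle with fast queries match the approximation $O(k)$\\
and the space $\Ot(fn^{1+1/k})$ that spanners provide?}
\end{center}

\subsection{Our Results}

We show that it can.

\begin{theorem}\label{thm:intro-oracle}
Let $G$ be an undirected graph with non-negative, integral, polynomially
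bounded vertex and edge lengths, and let $f,k\ge1$. There is a randomized
distance oracle for $f$ vertex and edge failures with approximation $O(k)$,
space $\Ot(fn^{1+1/k})$, update time $\Ot(f^5n^{1/k})$, query time $\Ot(f)$,
and polynomial construction time.
\end{theorem}

The model is that of \cite{Lon26}: an update supplies the failures, a query
supplies two vertices, and correctness holds with high probability for each
fixed failure set. Theorem~\ref{thm:oracle} is the precise statement. For
$k=\log n$ we get approximation $O(\log n)$ in space $\Ot(fn)$.

Every oracle with approximation $\alpha$ needs
$\Omega(fn(n/f)^{1/(\alpha+1)})$ bits, however slow it is.
Appendix~\ref{app:lower} recalls this bound, which comes from the construction
in \cite{BDPV18}, and shows that we meet it for all $f\le n/4$, up to the
constant factor in the approximation and polylogarithmic factors.

\paragraph{Fault-Tolerant Labeling Schemes.}
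A labeling scheme must answer a query from the labels of the two query vertices
and of the failed elements alone. For edge failures, Dory and Parter
\cite{DP21} obtained approximation $O(kf)$, and \cite{HLRS26} obtained $O(k^4)$
with label size $\Ot(f^4n^{1/k})$. For vertex failures, \cite{Lon26} obtained
$O(k^6)$ with label size $f^3n^{1/k}\log^{O(k)}n$.

\begin{theorem}\label{thm:intro-label}
In the setting of Theorem~\ref{thm:intro-oracle}, there is a randomized
distance labeling scheme for $f$ vertex and edge failures with approximation
$O(k)$ and label size $\Ot(f^3n^{1/k})$, computable in polynomial time.
\end{theorem}

\paragraph{What Remains Open.}
The constant in our $O(k)$ is large, and we do not know how to reach $2k-1$.
Our results are randomized, as are those of \cite{Lon26}, while those of
\cite{HLRS26} are deterministic. We do not claim that the update time or the
exponent of $f$ in the label size is optimal.

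\subsection{Our Techniques}

We keep the outline of \cite{HLRS26,Lon26}: the failures reveal a small
\emph{query graph} on vertices and clusters, and a region with many nearby
high-level vertices is attached to a cluster. The parts that determine the
approximation and the space are replaced.

\paragraph{A Hierarchy from Multiplicative Weights.}
One sampling distribution takes the place of the expander hierarchy and the
low-degree Steiner trees. Spreading congestion by multiplicative weights goes
back to work on oblivious routing, such as \cite{Rac08}. The metrics that mix
lengths with weights follow \cite{HHZ21,GHZ21}, and sampling vertices in
proportion to a fractional cut follows \cite{HRG22,Lon26}.

\paragraph{Local Lists and Route Selection.}
Denseness is measured at the length scale of the path, using nearest-vertex
lists similar to the bunches of \cite{TZ05}. A greedy sunflower-type argument
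\cite{ER60} selects a few routes to represent all the others. This does the job
of the shortcut sparsification and of the upward and downward denseness in
\cite{DP20,LPS25,Lon26}. Together with a new path decomposition, it makes the
approximation independent of the number of levels.

\section{Overview}

This section is informal, and the proofs do not depend on it.

\subsection{Warm-Up: Failures from a Known Distribution}

Suppose that each failed vertex is drawn from a known distribution $p$. Sample
about $n/2^i$ vertices from $p$ to form level $i$. A path that avoids the
levels above $i$ has $p$-mass $\Ot(2^i/n)$. Build a sparse cover in a metric
that adds length and mass, and join each level-$i$ vertex to the centers of its
clusters. These paths have length $O(k)$ times the scale and total mass
$\Ot(n^{1/k})$. So a failure cuts only $\Ot(n^{1/k})$ of them in expectation.
All other level-$i$ vertices of a cluster remain connected through its center.

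Since this works for every $p$, multiplicative weights gives a random choice of
$p$ for which it works for every fixed failure. The radius of the cover is the
only factor of $k$ so far.

\subsection{General Paths}

The failures reveal a small set of \emph{explicit} vertices. Cut the shortest
path at these vertices, and follow a piece from one end through the vertices at
which the level reaches a new maximum. Paying for a cluster at each such vertex
would multiply the approximation by the number of levels. Instead we follow
stored routes for as long as no failure is close. When a failure is close, it
identifies a cluster. We pay for that cluster at the scale of the stretch just
traversed, and start again. The stretches are disjoint, so the total cost is
$O(k)$ times the length of the piece.

Passing to a spanner first would cost a second factor of $k$. Instead each
vertex keeps $\Ot(fn^{1/k})$ edges. If an edge is dropped, both of its
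endpoints are attached to a common cluster at the scale of that edge.

\subsection{The Labeling Scheme}

Any two consecutive clusters in the argument above contain a common failure.
So the information that joins them can be stored in the label of that failure.

\section{Preliminaries}

Graphs are simple and undirected, and $n\ge2$. The length of a walk $Z$ is
$\ell(Z)$. We may assume that $k$ is an integer and $k=O(\log n)$.

\paragraph{Lengths.}
We assume that only edges have lengths, and that these are integers in $[1,W]$
with $W=\mathrm{poly}(n)$. To remove vertex lengths, give each edge $uv$ the
length $2\ell(uv)+\ell(u)+\ell(v)$. Twice the old $s$--$t$ distance is then the
new distance plus $\ell(s)+\ell(t)$. To remove zero lengths, replace $\ell$ by
$\alpha n\ell+1$, where the integer $\alpha$ is the approximation, and divide
each answer by $\alpha n$, rounding down.

A \emph{scale} is a power of two between $1$ and $10nW$. We write
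$\scale(\lambda)$ for the least scale that is at least $\lambda$.

\paragraph{Failures.}
Let $\Phi$ be the set of failed vertices and edges, and let
$G'=G\setminus\Phi$. A vertex is \emph{alive} if it is not in $\Phi$. Let $F$
consist of the failed vertices and the endpoints of the failed edges. After
doubling $f$, we have $|F|\le f$. An edge between alive vertices belongs to
$G'$ whenever one of its endpoints is outside $F$. Query vertices are alive.

\paragraph{Known Tools.}
We use two published results.

\begin{theorem}[Sparse covers \cite{AP90}]\label{thm:cover}
Given a graph with at most $n$ vertices and positive edge lengths, a radius
$\rho$, and an integer $k\ge1$, one can compute in polynomial time a family of
vertex sets with the following properties. Every ball of radius $\rho$ lies in
one of the sets. Every vertex lies in at most $2kn^{1/k}$ sets. Every set has a
center within distance $(2k-1)\rho$ of all its members.
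\end{theorem}

\begin{theorem}[\cite{CZ01}]\label{thm:apsp}
In an undirected weighted graph with $N$ vertices, $3$-approximations of all
distances can be computed in $\Ot(N^2)$ time.
\end{theorem}

\section{Vertex-Failure Approximate Distance Oracles}

\begin{theorem}\label{thm:oracle}
There is a randomized polynomial-time construction of a data structure of size
$\Ot(fn^{1+1/k})$ with the following operations.
\begin{itemize}
\item (Update) Given a set $\Phi$ of at most $f$ vertices and edges, process it
in time $\Ot(f^5n^{1/k})$.
\item (Query) Given $s$ and $t$, return in time $\Ot(f)$ a value that is at
least $\dist_{G'}(s,t)$.
\end{itemize}
For each fixed $\Phi$, with probability at least $1-n^{-10}$, every query
returns at most $O(k)\cdot\dist_{G'}(s,t)$.
\end{theorem}

We describe one copy of the structure, which succeeds with constant
probability. Section~\ref{sec:proof} combines $O(\log n)$ copies.

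\subsection{Building Blocks}

\paragraph{Parameters.}
Let $L=\lceil\log_2n\rceil$ and $\beta=100L$. A \emph{type} is a pair
$\tau=(i,h)$ of a level $i\in\{0,\dots,L\}$ and a scale $h$. Types are ordered
coordinatewise. Let $\omega$ be $\lceil2kn^{1/k}\rceil$ times the number of
types, and put
\[
\Lambda_0=102(L+1)\beta k\omega,\qquad \Lambda=1+2\Lambda_0,\qquad
K=80f\Lambda,\qquad \gamma=110k.
\]
Thus $\omega=\Ot(n^{1/k})$ and $K=\Ot(f\omega)$.

\subsubsection{Levels and Costs}

Let $p$ be a probability distribution on $V$, to be chosen in
Lemma~\ref{lem:mwu}. Draw independent uniform $\theta_v\in[0,1]$. The
\emph{level} $\lev(v)$ is the largest $i\in\{1,\dots,L\}$ with
$\theta_v\le p(v)n/2^i$, or $0$ if there is none. Let $V_i$ be the set of
vertices of level exactly $i$, and define the weights
\[
w_i(v)=\frac{p(v)\,n}{2^{i+1}\beta}.
\]
A path is \emph{light} if, for every $i$, each subpath whose vertices all have
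level at most $i$ has $w_i$-weight at most $1/10$.

\begin{observation}\label{ob:levels}
We have $\mathbb E|V_i|\le n/2^i$. If $\lev(v)\le i$, then $w_i(v)\le1/10$.
Each fixed path is light with probability at least $1-n^{-11}$.
\end{observation}
\begin{proof}
The first claim is immediate. The other two need no proof at $i=L$, since
$w_L(V)\le1/\beta$. For $i<L$ we have $\Pr[\lev(v)>i]=\min\{1,\beta w_i(v)\}$,
which gives the second claim. It also shows that a subpath of weight above
$1/10$ avoids the levels above $i$ with probability at most
$e^{-\beta/10}\le n^{-14}$. There are at most $n^3$ choices of a subpath and a
level.
\end{proof}

For $\tau=(i,h)$, the \emph{$\tau$-cost} of a walk $Z$ is
$\ell(Z)/(2h)+w_i(Z)$, where vertices are counted with multiplicity. Let
$\delta_\tau(u,v)$ be the least cost of a $u$--$v$ walk. Let
$d_\tau(u,v)=\delta_\tau(u,v)-w_i(v)$ be the least cost when the last vertex is
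not counted. We use the following facts without comment.
\begin{itemize}
\item $\delta_\tau$ is symmetric, and $d_\tau\le\delta_\tau$. Both satisfy the
triangle inequality.
\item Neither $\delta_\tau$ nor $d_\tau$ increases when $\tau$ increases.
\item If $\lev(v)\le i$, then $\delta_\tau(u,v)\le d_\tau(u,v)+1/10$.
\item A walk of cost at most $\rho$, with or without its last vertex, has
length at most $2\rho h$.
\end{itemize}

\subsubsection{Clusters}

For each $\tau=(i,h)$, take the subgraph induced by the vertices with
$w_i\le20$, and give each edge $uv$ the length
$\ell(uv)/(2h)+(w_i(u)+w_i(v))/2$. Apply Theorem~\ref{thm:cover} with
$\rho=20$. The resulting sets are the \emph{clusters} of type $\tau$. Each
vertex lies in at most $\omega$ clusters over all types.

For each member of a cluster, fix a \emph{hub path} to the center of cost at
most $40k$. Its length is at most $80kh$. For each $v$ with $\lev(v)\le i$, fix
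a cluster $\home_\tau(v)$ that contains every $u$ with
$\delta_\tau(v,u)\le20$. For a cluster $C$ of type $\tau$, let
\[
\core(C)=\{r\in C: \text{every $u$ with $\delta_\tau(r,u)\le14$ lies in }C\}.
\]
By the triangle inequality,
\begin{equation}\label{eq:core}
\delta_\tau(v,r)\le6\quad\Longrightarrow\quad r\in\core(\home_\tau(v)).
\end{equation}

\subsubsection{Lists and Routes}

For a type $\tau$ and a target set $T\subseteq V$, let $\List_\tau(r,T)$
consist of the first $K$ vertices $u\in T$ reachable from $r$, or all of them
if there are fewer. The order is by $d_\tau(r,u)$, with ties broken by a fixed
order on $V$. If $r\in T$, then $r$ is its own first entry. The lists with
$T=V_j$ for some $j$ are called \emph{level lists}.

For each $u\in T$, fix a tree of cheapest paths into $u$. For
$u\in\List_\tau(r,T)$, the \emph{route} $(r,u)$ is the path in this tree from
the \emph{source} $r$ to the \emph{target} $u$. Its \emph{body} is its vertex
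set without $u$, except that the \emph{trivial} route $(u,u)$ has body $\{u\}$.
A route is \emph{short} if $d_\tau(r,u)\le2$, and \emph{damaged} if its body
meets $F$. An undamaged route with an alive target lies in $G'$.

\begin{observation}\label{ob:lists}
If $x$ lies on the route $(r,u)$, then $u\in\List_\tau(x,T)$.
\end{observation}
\begin{proof}
We have $d_\tau(r,u)=d_\tau(r,x)+d_\tau(x,u)$. So every target that precedes
$u$ in the order of $x$ also precedes $u$ in the order of $r$.
\end{proof}

Hence the vertices that list $u$ form a subtree rooted at $u$. With the entry
$u$ of $\List_\tau(r,T)$ we store the DFS interval of $r$ in that subtree, and
whether $d_\tau(r,u)$ is at most $1$ or at most $2$. A vertex $x$ lies on
$(r,u)$ exactly when it lists $u$ and its interval contains that of $r$. So,
after sorting the entries in the lists of the vertices of $F$, we can test any
route for damage in $\Ot(1)$ time.

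\begin{definition}[Richness]
A vertex $v$ of level $i<j$ is \emph{$(j,h)$-rich} if at least $K$ vertices
$u\in V_j$ satisfy $d_{i,h}(v,u)\le11$. In this case the $K$ routes given by
$\List_{i,h}(v,V_j)$ are its \emph{rich routes} for $(j,h)$.
\end{definition}

\begin{lemma}\label{lem:rich}
Let $\lev(v)=i<j=\lev(y)$ and $\tau=(i,h)$. Suppose $\delta_\tau(v,x)\le5$ and
$d_\tau(v,y)\le1$. Then $y\in\List_\tau(x,V_j)$, or $v$ is $(j,h)$-rich.
\end{lemma}
\begin{proof}
We have $d_\tau(x,y)\le6$. If $x$ does not list $y$, then it lists $K$ vertices
$u$ with $d_\tau(x,u)\le6$. Each of them has $d_\tau(v,u)\le11$.
\end{proof}

\subsubsection{Choosing the Distribution}

Define
\begin{align*}
\load_v(x)={}&\#\{\text{clusters of level $\lev(v)$ in which the hub path of
$v$ contains }x\}\\
&+\tfrac1K\,\#\{\text{rich routes of $v$, over all $(j,h)$, whose body
contains }x\}.
\end{align*}
Put $\load(x)=\sum_v\load_v(x)$ and $\load(F)=\sum_{x\in F}\load(x)$.

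\begin{lemma}\label{lem:mwu}
In randomized polynomial time we can choose $p$ and the levels so that
$\mathbb E\,\load(x)\le\Lambda$ for every vertex $x$, and each fixed path is
light with probability at least $1-n^{-11}$.
\end{lemma}
\begin{proof}
First fix any $p$. A vertex $v\in V_i$ has at most $\omega$ hub paths, each of
$w_i$-weight at most $40k$. It is rich for at most $\omega$ pairs $(j,h)$, and
the body of each rich route has $w_i$-weight at most $11$. Therefore
\[
\sum_xp(x)\load_v(x)=\frac{2^{i+1}\beta}{n}\sum_xw_i(x)\load_v(x)
\le\frac{2^{i+1}\beta}{n}\cdot51k\omega .
\]
Sum over $v$ and use $\mathbb E|V_i|\le n/2^i$. This gives
\begin{equation}\label{eq:avg}
\mathbb E\sum_xp(x)\load(x)\le\Lambda_0 .
\end{equation}

Every load is at most $M=2n\omega$. We run $ML$ rounds, starting with
$q_1\equiv1$. In round $t$, let $p_t$ be proportional to $q_t$. Draw fresh
levels from $p_t$, compute the clusters, level lists and loads $\load^t$, and
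set $q_{t+1}(x)=q_t(x)(1+\load^t(x)/M)$. All numbers are rationals with
polynomially many bits.

Let $a_t=\sum_xp_t(x)\load^t(x)$. Round $t$ multiplies $\sum_xq(x)$ by
$1+a_t/M$. Since $2^y\le1+y\le e^y$ on $[0,1]$, every $x$ satisfies
\[
2^{\sum_t\load^t(x)/M}\le q_{ML+1}(x)\le n\,e^{\sum_ta_t/M}.
\]
Thus $\sum_t\load^t(x)\le ML+2\sum_ta_t$. Output the distribution and the
levels of a uniformly random round. Inequality~\eqref{eq:avg} and
Observation~\ref{ob:levels} hold in each round conditionally on the earlier
rounds, which proves both claims.
\end{proof}

The rest of the construction is deterministic.

\subsubsection{Selecting Routes}

A vertex $r$ is \emph{$\tau$-clean} if $r\notin F$ and $\delta_\tau(r,x)>4$ for
all $x\in F$.

Let $\mathcal R$ be a family of short routes with a common type $\tau$ and a
common target set, and let $m\ge1$. Define $\Sel_m(\mathcal R)$ by scanning
$\mathcal R$ in any order and selecting $(r,u)$ unless
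\begin{enumerate}
\item[(a)] $(f+1)m$ selected routes already have target $u$, or
\item[(b)] $m$ selected routes with target $u$ have bodies that meet the body
of $(r,u)$.
\end{enumerate}
Stop as soon as $2(f+1)mK$ routes have been selected. In that case the
selection is \emph{full}. The selection does not depend on the failures.

\begin{lemma}\label{lem:select}
Let $B$ be a set of fewer than $m$ vertices. Call a route \emph{usable} if it
is undamaged and its source is outside $B$.
\begin{enumerate}
\item If $\Sel_m(\mathcal R)$ is full, its usable routes have at least $K$
distinct targets.
\item Suppose it is not full. Let $(r,u)\in\mathcal R$ with $r\notin B$, where
$r$ is $\tau$-clean or $r=u\notin F$. Then $\Sel_m(\mathcal R)$ contains a
usable route with target $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (b), a vertex lies in the bodies of at most $m$ selected routes with a given
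target. By Observation~\ref{ob:lists}, it lies in bodies for at most $K$
targets. So at most $fmK$ selected routes are damaged. At most $(m-1)K$ have
their source in $B$. A full selection therefore has more than $(f+1)mK$ usable
routes, and at most $(f+1)m$ of them share a target. This proves part 1.

In part 2, the route $(r,u)$ is usable, so we are done if it was selected.
Routes with the same target have distinct sources. If $(r,u)$ was rejected by
(a), then at most $fm$ of the $(f+1)m$ routes are damaged and at most $m-1$
start in $B$, so one is usable. Suppose it was rejected by (b). Then it is not
trivial, because no other body with target $u$ contains $u$. So $r$ is clean.
Every vertex $x$ in the bodies of the $m$ routes has $\delta_\tau(r,x)\le2+2$.
Hence these routes are undamaged, and one of them starts outside $B$.
\end{proof}

\subsubsection{Kept Edges, Fans, and Tables}

\paragraph{Kept Edges.}
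A vertex $z$ is \emph{$(j,h)$-busy} if $\lev(z)\le j$ and $z$ has at least $K$
edges of length at most $h$ into $V_j$. Each vertex $z$ \emph{keeps}
\begin{itemize}
\item for each $j\ge\lev(z)$, its $K$ shortest edges into $V_j$, and
\item for each scale $h$, any $K$ edges of length at most $h$ to
$(\lev(z),h)$-busy vertices.
\end{itemize}
In both cases it keeps all eligible edges if there are fewer than $K$. An edge
is \emph{kept} if one of its endpoints keeps it. Let $N_h[a]$ consist of $a$
and the vertices joined to $a$ by a kept edge of length at most $h$.

\paragraph{Fans.}
For a vertex $a$, a type $\tau=(i,h)$, and a level $j>i$ with $j\ge\lev(a)$,
let $\mathcal R$ be the family of short routes of type $\tau$ into $V_j$ with
source in $N_h[a]$. The \emph{fan} of $a$ for $(\tau,j)$ is
$\Sel_1(\mathcal R)$.

A vertex is \emph{$(j,h)$-solid} if it is $(j,h)$-busy, or if for some $i<j$ it
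has a full fan for $((i,h),j)$. Define
\[
U_{j,h}=V_j\cup\{(j,h)\text{-rich vertices}\}\cup
\{(j,h)\text{-solid vertices}\}.
\]
All members of $U_{j,h}$ have level at most $j$. We also build the lists
$\List_\tau(\cdot,U_{j,h})$ for all $\tau\le(j,h)$. In total there are $\Ot(1)$
families of lists.

\paragraph{Tables.}
Let $C$ be a cluster of type $(j,h)$, and let $g$ be a vertex or a cluster. The
\emph{sources} of the pair $(g,C)$ are the vertices of
\[
\core(C)\cap N_h[g]\ \text{ if $g$ is a vertex},\qquad
\core(C)\cap\core(g)\cap U_\sigma\ \text{ if $g$ is a cluster of type }\sigma.
\]
For each $\tau\le(j,h)$, let $\mathcal R$ be the family of short routes of type
$\tau$ into $U_{j,h}$ that start at these sources. The \emph{table} of $(g,C)$
for $\tau$ is $\Sel_1(\mathcal R)$ if $g$ is a vertex, and
$\Sel_K(\mathcal R)$ if $g$ is a cluster.

\subsection{The Query Graph}\label{sec:Q}

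If $\load(F)>K/8$, this copy answers $\infty$ to every query. From now on we
assume $\load(F)\le K/8$. Let
\[
D=F\cup\Big\{v:\sum_{x\in F}\load_v(x)\ge\tfrac12\Big\}.
\]
Then $|D|\le f+K/4<K/2$. If $v\notin D$, its hub paths in the clusters of level
$\lev(v)$ avoid $F$. Also, for each $(j,h)$, fewer than $K/2$ of its rich
routes are damaged.

A member of $U_{j,h}$ is \emph{good} if it lies outside $D$, or if it is alive
and $(j,h)$-solid.

\begin{lemma}\label{lem:anchor}
From every good $u\in U_{j,h}$ there is a walk in $G'$ of $(j,h)$-cost at most
$12$ to a vertex of $V_j\setminus D$.
\end{lemma}
\begin{proof}
If $u\in V_j\setminus D$, take the empty walk. If $u$ is rich and outside $D$,
then fewer than $K/2$ of its rich routes are damaged and fewer than $K/2$ end
in $D$. Take any other one. If $u$ is alive and busy, one of its $K$ edges into
$V_j$ ends outside $D$. If $u$ is alive and has a full fan, then by
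Lemma~\ref{lem:select} the fan has an undamaged route $(r,u')$ with
$u'\notin D$. Go from $u$ to $r$ and follow this route, at cost at most $3$.
\end{proof}

\begin{lemma}\label{lem:dropped}
Let $zy$ be an edge that is not kept, with $\lev(z)\le\lev(y)=j$. Then $z$ has
a kept edge of length at most $\ell(zy)$ into $V_j\setminus D$. For every scale
$h\ge\ell(zy)$, the set $N_h[y]$ meets $U_{j,h}\setminus D$.
\end{lemma}
\begin{proof}
The vertex $z$ keeps $K$ edges into $V_j$ that are no longer than $zy$. So $z$
is $(j,h_0)$-busy for $h_0=\scale(\ell(zy))$. Since $y$ does not keep $zy$, it
keeps $K$ other edges of length at most $h_0$ to $(j,h_0)$-busy vertices. These
vertices are also $(j,h)$-busy. Both claims follow from $|D|<K$.
\end{proof}

\subsubsection{Nodes in the Query Graph}

Let $X$ be a set of alive vertices that contains every alive vertex of $D$ and
every alive entry of a level list of a vertex of $F$. Its members are
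\emph{explicit}. The oracle uses the smallest such set, so $|X|=\Ot(fK)$. The
nodes of the query graph $Q$ are the explicit vertices and the clusters that
meet $X\cup F$. A cluster node stands for the center of the cluster.

\subsubsection{Links in the Query Graph}

A pair $(g,C)$ is \emph{examined} in each of the following cases:
\begin{itemize}
\item $g\in X\cap C$;
\item $g\in X$, and $g$ is an entry of a level list of some $x\in F\cap C$;
\item $g$ is a cluster, and $g\cap C\cap F\neq\emptyset$.
\end{itemize}
Write $h_g$ for the scale of $g$ if $g$ is a cluster, and put $h_g=0$ if $g$ is
a vertex. The graph $Q$ has four kinds of undirected links.
\begin{enumerate}
\item[(L1)] A kept edge of $G'$ between explicit vertices is a link of the same
length.
\item[(L2)] Let $a,b\in X$. If a fan of $a$ with scale $h$ has an undamaged
route with target $b$, then $ab$ is a link of length $5h$.
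\item[(L3)] If $a\in X$ is $(j,h)$-solid and lies in the core of a cluster $C$
of type $(j,h)$, then $aC$ is a link of length $\gamma h$.
\item[(L4)] Let $(g,C)$ be examined. Suppose one of its tables has an undamaged
route whose target is good and, if $g$ is a cluster, whose source is outside
$D$. Then $gC$ is a link of length $\gamma(h_g+h_C)$.
\end{enumerate}

\subsubsection{Lower Bounding Distances in the Query Graph}

\begin{lemma}\label{lem:sound}
Every link is at least as long as the distance in $G'$ between the vertices for
which its ends stand. This remains true if each fan and table in (L2) and (L4)
is replaced by the whole family from which it was selected.
\end{lemma}
\begin{proof}
This is clear for (L1). For (L2), the source of the route is outside $F$. So
$G'$ contains a walk from $a$ to $b$ made of at most one edge of length at most
$h$ and a route of length at most $4h$.

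Now let $C$ have type $(j,h)$. Suppose that $r\in\core(C)$ has a walk in $G'$
of cost at most $14$ to some $u^*\in V_j\setminus D$. Then $u^*\in C$, and its
hub path avoids $F$. So $r$ is within distance $(28+80k)h$ of the center in
$G'$. For (L3), Lemma~\ref{lem:anchor} supplies such a walk from $a$. For (L4),
follow the route $(r,u)$, at cost at most $2$, and apply Lemma~\ref{lem:anchor}
to $u$. If $g$ is a vertex, then $\dist_{G'}(g,r)\le h$, because $r\notin F$.
If $g$ is a cluster of type $\sigma$, then $r$ is a good member of $U_\sigma$
in $\core(g)$. So the same argument puts $r$ within $(28+80k)h_g$ of the center
of $g$. Finally, $29+80k\le\gamma$.
\end{proof}

\subsection{Upper Bounding Distances in the Query Graph}

The next lemma is our main way of finding links.

\begin{lemma}\label{lem:link}
Let $(g,C)$ be examined, where $C$ has type $(j,h)$. Let $r$ be a source of
$(g,C)$, with $r\notin D$ if $g$ is a cluster. Then $Q$ has the (L4) link $gC$
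if either
\begin{enumerate}
\item[(i)] $r\in U_{j,h}\setminus D$, or
\item[(ii)] for some $\tau\le(j,h)$, the vertex $r$ is $\tau$-clean and
$d_\tau(r,u)\le2$ for a good $u\in U_{j,h}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (i), consider the trivial route $(r,r)$, for $\tau=(j,h)$. In case
(ii), $\List_\tau(r,U_{j,h})$ contains $u$ or $K$ targets that precede it.
Either way there is a short route from $r$ to a good target. Apply
Lemma~\ref{lem:select} to the table for $\tau$, with $B=\emptyset$ if $g$ is a
vertex and $B=D$ if $g$ is a cluster. The table has a usable route to the same
good target, or usable routes to $K$ distinct targets. In the latter case one
of the targets is outside $D$.
\end{proof}

\subsubsection{Cutting the Witness Path into Pieces}

\begin{definition}[Pieces]
A \emph{piece} is a walk in $G'$ with at least one edge. Each of its two ends
$a$ comes with two marked positions on the walk, its \emph{base} $v$ and its
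\emph{first record} $z$, and has one of three kinds.
\begin{itemize}
\item \emph{Plain:} $a\in X$, the next vertex is $v=z$, and the edge $az$ is
kept.
\item \emph{Raised:} $v=a\in X$, and all vertices from $a$ to $z$ have level at
most $\lev(z)$. Moreover, $N_h[a]$ meets $U_{\lev(z),h}\setminus D$ for every
scale $h$ that is at least the length of the walk from $a$ to $z$.
\item \emph{Free:} $a=v=z\notin X$.
\end{itemize}
The first record of the left end is not later than that of the right end. These
two vertices and all vertices between them are non-explicit. Finally, for every
$i$, each subwalk whose vertices have level at most $i$ has $w_i$-weight at
most $1/2$.
\end{definition}

The last condition has the following consequence, which we use throughout. Take
a subwalk of length at most $h$, traversed in either direction, from $u$ to
$u'$.
\begin{equation}\label{eq:walk}
\begin{aligned}
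&\text{If all its vertices have level at most $i$, then }
\delta_{i,h}(u,u')\le1.\\
&\text{If all but the last have level at most $i$, then }d_{i,h}(u,u')\le1.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:cut}
Let $P$ be a light $s$--$t$ path in $G'$, with $s\neq t$. Then $s$ is joined to
$t$ by a sequence of pieces and links of $Q$. The pieces have total length at
most $5\ell(P)$, and the links have total length $O(k)\ell(P)$. The only free
ends are $s$, if $s\notin X$, and $t$, if $t\notin X$.
\end{lemma}
\begin{proof}
Cut $P$ at its explicit vertices into segments.

Suppose a segment is a single edge $ab$ with $a,b\in X$. If the edge is kept,
use (L1). Otherwise let $j=\max\{\lev(a),\lev(b)\}$, $h=\scale(\ell(ab))$ and
$C=\home_{j,h}(a)$. By Lemma~\ref{lem:dropped}, both $N_h[a]$ and $N_h[b]$ meet
$U_{j,h}\setminus D$. The vertices in question, and $a$ and $b$ themselves, lie
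in $\core(C)$ by \eqref{eq:core}. So Lemma~\ref{lem:link}(i) gives the links
$aC$ and $bC$.

Every other segment becomes a piece. A non-explicit end is free. Consider an
explicit end $a$, whose neighbor $z$ on the segment is non-explicit.
\begin{enumerate}
\item If $az$ is kept, the end is plain.
\item If $az$ is not kept and $\lev(z)\ge\lev(a)$, the end is raised with first
record $z$, by Lemma~\ref{lem:dropped}.
\item Otherwise $az$ is not kept and $\lev(z)<\lev(a)=j$.
Lemma~\ref{lem:dropped} gives a kept edge $zu$ with $u\in V_j\setminus D$ and
$\ell(zu)\le\ell(az)$. This edge is in $G'$.

If $u\notin X$, replace $a,z$ by $a,z,u,z$. By the second claim of
Lemma~\ref{lem:dropped}, the end is raised with first record $u$.

If $u\in X$, let $h=\scale(\ell(az))$ and $C=\home_{j,h}(a)$. As above, $aC$ is
a link. So is $uC$, by Lemma~\ref{lem:link}(i) with $r=u$. Replace the end $a$
by $u$, which is a plain end.
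\end{enumerate}
Each end adds at most twice the length of the segment. It also adds at most two
vertex occurrences. In a subwalk with levels at most $i$, the original
occurrences form a subpath of $P$ and weigh at most $1/10$. The at most four
new ones weigh at most $1/10$ each. So the weight condition holds.
\end{proof}

Fix a piece. Let $H$ be the scale of its length, and let $j$ be the largest
level between its two bases, inclusive. This level is attained between the two
first records, hence at a non-explicit vertex. The piece is \emph{clean} if the
bases and all vertices between them are $(j,H)$-clean. Otherwise it is
\emph{dirty}.

\subsubsection{Clean Pieces}

\begin{lemma}\label{lem:clean}
If a clean piece has explicit ends $a$ and $b$, then $\dist_Q(a,b)=O(k)H$.
\end{lemma}
\begin{proof}
Let $v$ and $v'$ be the bases of $a$ and $b$. Put $\tau=(j,H)$,
$J=\max\{j,\lev(a),\lev(b)\}$ and $C=\home_{J,H}(v)$. By \eqref{eq:core} and
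\eqref{eq:walk}, the whole piece lies in $\core(C)$. So $(a,C)$ and $(b,C)$ are
examined, and they have the $\tau$-clean sources $v$ and $v'$, respectively. By
Lemma~\ref{lem:link}(ii), it suffices to find a good $u\in U_{J,H}$ with
$d_\tau(v,u)\le2$ and $d_\tau(v',u)\le2$.

If $J=j$, take a non-explicit vertex of level $j$ on the piece. Otherwise we
may assume that $\lev(b)=J>j$. Then the end $b$ is plain and
$d_\tau(v,b)\le1$. If $b\notin\List_\tau(v,V_J)$, this list has an entry
$u\notin D$ with $d_\tau(v,u)\le1$. Then $d_\tau(v',u)\le2$, and we are done.

It remains to treat the case $b\in\List_\tau(v,V_J)$. The route $(v,b)$ belongs
to the family that defines the fan of $a$ for $(\tau,J)$. If the fan is not
full, Lemma~\ref{lem:select} gives an (L2) link $ab$ of length $5H$. If it is
full, then $a$ is $(J,H)$-solid, and (L3) gives the link $aC$. Moreover, $a$ is
then a good member of $U_{J,H}$ with $d_\tau(v',a)\le1$. So
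Lemma~\ref{lem:link}(ii) gives the link $bC$.
\end{proof}

\subsubsection{Dirty Pieces}

Fix one end $a$ of a dirty piece, and walk from its first record to the first
record of the other end. The \emph{records} of $a$ are its first record and
each later position whose level exceeds all previous levels on this walk. They
are non-explicit, and the last one has level $j$. Write $y^+$ for the record
after $y$.

We group the records into \emph{steps}. Step $1$ starts at $a$, has $v_1$ equal
to the base of $a$, and scans the records beginning with the first. Step $m>1$
starts at $v_m=y_{m-1}^+$ and scans the records beginning with $v_m$. For a
record $y$ other than the last, let
\[
\tau_m(y)=\big(\lev(y),\ \scale(\text{length of the walk from the start of
step $m$ to }y^+)\big).
\]
Step $m$ stops at the first scanned record $y_m$ such that either $y_m$ is the
last record, or $v_m$ is not $\tau_m(y_m)$-clean. If $y_m$ is the last record,
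put $q=m$ and $h_m=H$, and finish. Otherwise let $h_m$ be the scale of
$\tau_m(y_m)$. Write $i_m=\lev(y_m)$.

\begin{observation}\label{ob:steps}
The steps have the following properties.
\begin{enumerate}
\item For each $m$, some $x_m\in F$ has $\delta_{i_m,h_m}(y_m,x_m)\le5$.
\item Either $y_m$ is the first record scanned in step $m$, or there is a type
$\tau\le(i_m,h_m)$, of level at least $\lev(v_m)$, such that $v_m$ is
$\tau$-clean and $d_\tau(v_m,y_m)\le1$.
\item $\sum_mh_m\le3H$.
\item For $m<q$, the vertex $y_m$ is $(\lev(v_{m+1}),h_m)$-rich.
\end{enumerate}
\end{observation}
\begin{proof}
For part 1, some vertex $v$ of the piece with $\delta_{i_m,h_m}(v,y_m)\le1$ is
not $(i_m,h_m)$-clean. Indeed, for $m<q$ we can take $v=v_m$, and for $m=q$ we
use that the piece is dirty. Some $x_m\in F$, possibly $v$ itself, is within
cost $4$ of $v$.

For part 2, take $\tau=\tau_m(y)$ for the record $y$ preceding $y_m$, and use
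\eqref{eq:walk}. For part 3, the walks that define $h_1,\dots,h_{q-1}$ are
consecutive parts of the piece, and each such $h_m$ is less than twice the
length of its walk.

For part 4, we have $d_{i_m,h_m}(y_m,v_{m+1})\le1$. The vertex $v_{m+1}$ is
alive and non-explicit, so it is in no level list of $x_m$. Apply
Lemma~\ref{lem:rich}.
\end{proof}

We call $C_1=\home_{i_1,h_1}(v_1)$ the \emph{first cluster} of the end $a$.

\begin{lemma}\label{lem:dirty}
The first clusters of the two ends of a dirty piece are nodes of $Q$ at
distance $O(k)H$. If an end $a$ is explicit, then its distance in $Q$ to its
first cluster is $O(k)H$.
\end{lemma}
\begin{proof}
Put $h_0=0$ and define
\[
C_m=\home_{i_m,\,\max\{h_{m-1},h_m\}}(v_m)\quad(m\le q),\qquad
C_m^+=\home_{\lev(v_{m+1}),\,h_m}(v_m)\quad(m<q).
\]
By Observation~\ref{ob:steps}(1) and \eqref{eq:walk}, the vertex $x_m$ is
within cost $6$ of $v_m$ in type $(i_m,h_m)$. For $m<q$, it is also within cost
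$6$ of $v_{m+1}$ in type $(\lev(v_{m+1}),h_m)$. Hence $x_m\in C_m$ for every
$m$, and $x_m\in C_m^+\cap C_{m+1}$ for $m<q$. So all these clusters are nodes,
and the pairs $(C_m,C_m^+)$ and $(C_m^+,C_{m+1})$ are examined. Each core
membership below follows from \eqref{eq:core} and \eqref{eq:walk}.

\medskip\noindent\underline{The link $C_mC_m^+$.}
The vertex $y_m\notin D$ lies in both cores. It has level $i_m$, so it is a
source of the pair. By Observation~\ref{ob:steps}(4),
Lemma~\ref{lem:link}(i) applies.

\medskip\noindent\underline{The link $C_m^+C_{m+1}$.}
The vertex $v_{m+1}\notin D$ lies in both cores and has the level of $C_m^+$,
so it is a source. If $v_{m+1}=y_{m+1}$, apply Lemma~\ref{lem:link}(i).
Otherwise apply Lemma~\ref{lem:link}(ii) with $u=y_{m+1}$, using
Observation~\ref{ob:steps}(2).

\medskip\noindent\underline{Joining the two ends.}
By Observation~\ref{ob:steps}(3), these links lead from $C_1$ to $C_q$ with
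total length $O(k)H$. The other end similarly leads to a last cluster $C'$.
Both $C_q$ and $C'$ have type $(j,H)$. Both contain $x_q$, and both cores
contain $y_q\in V_j\setminus D$. So Lemma~\ref{lem:link}(i) links them. This
proves the first claim.

\medskip\noindent\underline{A raised end.}
Here $a=v_1\in C_1$, so $(a,C_1)$ is examined. If $y_1$ is the first record,
then $N_{h_1}[a]$ contains some $r\in U_{i_1,h_1}\setminus D$, by the
definition of a raised end. This $r$ is within cost $1$ of $a$, so it is a
source, and Lemma~\ref{lem:link}(i) applies. Otherwise
Lemma~\ref{lem:link}(ii) applies with $r=a$ and $u=y_1$.

\medskip\noindent\underline{A plain end.}
Here $v_1\in N_{h_1}[a]$. Let $i\ge i_1$ be any level with
$y_1\in U_{i,h_1}$, and let $C=\home_{i,h_1}(v_1)$. By
Observation~\ref{ob:steps}(2) and Lemma~\ref{lem:link} with $r=v_1$,
\begin{equation}\label{eq:plain}
\text{if $(a,C)$ is examined, then $aC$ is a link.}
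\end{equation}
If $\lev(a)\le i_1$, then $a\in C_1$, and we use \eqref{eq:plain} with $i=i_1$.

Otherwise $d_{i_1,h_1}(y_1,a)\le1$, and Lemma~\ref{lem:rich} leaves two cases.
In the first, $a$ is in a level list of $x_1\in C_1$. Then $(a,C_1)$ is
examined, and we again use \eqref{eq:plain} with $i=i_1$. In the second, $y_1$
is $(\lev(a),h_1)$-rich. Take $i=\lev(a)$. Then $C$ contains $a$ and $x_1$, so
\eqref{eq:plain} gives the link $aC$. The pair $(C_1,C)$ is examined, and
Lemma~\ref{lem:link}(i) with $r=y_1$ gives the link $C_1C$.
\end{proof}

Lemmas~\ref{lem:cut}, \ref{lem:clean} and \ref{lem:dirty} together give the
following.

\begin{lemma}\label{lem:explicit}
If $s,t\in X$ are joined in $G'$ by a light path $P$, then
$\dist_Q(s,t)=O(k)\ell(P)$.
\end{lemma}

\subsection{The Query Algorithm}

The update phase computes $3$-approximations $\tilde d$ of all distances in
$Q$. We put $\tilde d(g,g)=0$ for every vertex or cluster $g$, even if it is
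not a node. In all other cases involving a non-node, $\tilde d=\infty$.

\paragraph{Ports.}
If $s=t$, the query returns $0$. Otherwise each $z\in\{s,t\}$ receives a set of
\emph{ports} with \emph{prices}. An explicit $z$ is its own port, at price $0$.
For a non-explicit $z$, do the following for each type $\tau=(i,h)$ and level
$j$ with $\lev(z)\le i\le j$. Scan the first $f+1$ entries of
$\List_\tau(z,V_j)$ for the first alive $u$ such that $d_\tau(z,u)\le1$ and the
route $(z,u)$ is undamaged. Suppose the scan finds such a $u$.
\begin{itemize}
\item If $u\in X$, then $u$ is a \emph{vertex port} of $z$, at price $2h$.
\item If $u\notin X$, then for each scale $h'\ge h$, each of $\home_{j,h'}(s)$
and $\home_{j,h'}(t)$ that is defined and contains $u$ is a port of $z$, at
price $\gamma h'$. In particular, $\home_{j,h'}(z)$ is a port of $z$.
\end{itemize}
The query returns the minimum of
$\mathrm{price}(g)+\tilde d(g,g')+\mathrm{price}(g')$ over the ports $g$ of $s$
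and $g'$ of $t$. There are $\Ot(1)$ scans and ports, so this takes $\Ot(f)$
time.

Each price is at least the distance in $G'$ from $z$ to the vertex for which
the port stands. For a cluster port, this is because the hub path of
$u\notin D$ avoids $F$. By Lemma~\ref{lem:sound}, the answer is at least
$\dist_{G'}(s,t)$.

\begin{observation}\label{ob:scan}
Suppose some alive $u_0\in V_j$ has $d_\tau(z,u_0)\le1$, and that $z$ is
$\tau$-clean or $u_0=z$. Then the scan for $(\tau,j)$ finds a vertex.
\end{observation}
\begin{proof}
If $u_0=z$, the first entry qualifies. Otherwise the scan includes $u_0$, or
$f+1$ entries that precede $u_0$, one of which is alive. The route to that
entry is undamaged because $z$ is clean.
\end{proof}

\begin{lemma}\label{lem:query}
Suppose every two vertices connected in $G'$ are joined by a light shortest
path of $G'$. Then every query returns at most $O(k)\cdot\dist_{G'}(s,t)$.
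\end{lemma}
\begin{proof}
Let $\lambda=\dist_{G'}(s,t)$ be finite and positive. First suppose that no
non-explicit endpoint has a vertex port of price at most $20\lambda$. Apply
Lemma~\ref{lem:cut} to a light shortest path. Every piece has $H\le10\lambda$.
So any vertex found by a scan of scale at most $H$ is non-explicit. Pieces with
two explicit ends are handled by Lemmas~\ref{lem:clean} and \ref{lem:dirty}.
Consider a piece with a free end, say $s$, and define $j$ and $H$ as before.

Suppose the piece is dirty. By Observations~\ref{ob:steps}(2) and
\ref{ob:scan} with $u_0=y_1$, the first cluster $\home_{i_1,h_1}(s)$ is a port
of $s$, of price at most $\gamma H$. Lemma~\ref{lem:dirty} connects it to the
other end if that end is explicit. If the other end is the free end $t$, the
lemma connects it to the first cluster of $t$, which is likewise a port of $t$.

Suppose the piece is clean, and put $\tau=(j,H)$. If both ends are free, apply
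Observation~\ref{ob:scan} to $s$ and to $t$, with $u_0$ a vertex of level $j$
on the piece. Both vertices found are within cost $3$ of $s$. So
$\home_\tau(s)$ is a common port of $s$ and $t$.

Now let the other end $b$ be explicit, with base $v'$, and put
$J=\max\{j,\lev(b)\}$. Apply Observation~\ref{ob:scan} to $s$ and $(\tau,J)$,
where $u_0$ is a vertex of level $J$ on the piece. The scan finds
$u\in V_J\setminus X$ with $d_\tau(s,u)\le1$, and $C=\home_{J,H}(s)$ is a port
of $s$. The whole piece lies in $\core(C)$, and $d_\tau(v',u)\le2$. So
Lemma~\ref{lem:link}(ii) gives the link $bC$. Summing over the pieces proves
the bound in this case.

In general, while some non-explicit endpoint has a vertex port whose price is
at most $20$ times the current distance, replace that endpoint by the port.
This happens at most twice, and each time the distance grows by a factor of at
most $21$. Apply the argument above to the final pair. If only one endpoint was
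replaced, that argument uses only the home clusters of the other endpoint, and
these are ports in the original query too. The prices of the replacements add
$O(\lambda)$.
\end{proof}

\subsection{Oracle Construction and the Update Algorithm}\label{sec:store}

\paragraph{What Is Stored.}
We store the following in balanced search trees.
\begin{itemize}
\item The levels, the cluster and core memberships, the home clusters, and the
solid flags. These take $\Ot(n\omega)$ space.
\item All lists and all kept edges. These take $\Ot(nK)$ space.
\item The values $\load(x)$ and all nonzero values $\load_v(x)$. If
$\sum_x\load(x)>10n\Lambda$, we discard the copy. Otherwise there are at most
$10n\Lambda K$ nonzero values, since each is at least $1/K$.
\item The nonempty tables of pairs of clusters. A route $(r,u)$ occurs in a
table of $(g,C)$ only if $r\in g\cap C$. So these take $\Ot(nK\omega^2)$ space.
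\item For each fan of a vertex $a$, and each nonempty table of a pair $(a,C)$,
only the \emph{sources} of the selected routes. Such a source $r$ equals $a$ or
is joined to it by a kept edge, and for a table $r\in C$. So these take
$\Ot(nK\omega)$ space.
\end{itemize}
The total space is $\Ot(fn\omega^3)$.

\paragraph{The Update Algorithm.}
We check that $\load(F)\le K/8$, and compute $D$ from the at most $K^2$ nonzero
values $\load_v(x)$ with $x\in F$. From the lists of the vertices of $F$ we
compute $X$ and prepare the damage test. The links (L1) and (L3) are read off
the data of the explicit vertices.

There are $\Ot(|X|\omega)=\Ot(fK\omega)$ fans of explicit vertices and tables
of examined pairs $(a,C)$. Each has $O(fK)$ stored sources. We test every short
route in the relevant list of each stored source. These routes include all
selected routes and belong to the family from which the selection was made. So
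we find all required links, and any additional link is sound by
Lemma~\ref{lem:sound}. This takes $\Ot(f^2K^3\omega)$ time.

There are at most $f\omega^2$ examined pairs of clusters, each with
$\Ot(fK^2)$ stored routes. Finally, $Q$ has $\Ot(fK\omega)$ nodes, so
Theorem~\ref{thm:apsp} computes $\tilde d$ in $\Ot(f^2K^2\omega^2)$ time. The
total update time is $\Ot(f^5\omega^4)$.

\subsection{Proof of Theorem~\ref{thm:oracle}}\label{sec:proof}

Fix $\Phi$, and fix one shortest path of $G'$ for each connected pair of
vertices. By Lemma~\ref{lem:mwu}, Markov's inequality and a union bound, each
of the following events has probability at most $1/10$:
\begin{itemize}
\item $\sum_x\load(x)>10n\Lambda$;
\item $\load(F)>K/8=10f\Lambda$;
\item one of the fixed paths is not light.
\end{itemize}
A copy never underestimates a distance. By Lemma~\ref{lem:query}, with
probability at least $7/10$ it answers all queries within a factor $O(k)$. Take
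$O(\log n)$ independent copies and return the smallest answer. Running the
construction with $4k$ in place of $k$ gives $\omega^4=\Ot(n^{1/k})$, and hence
the stated space and time bounds.\qed

\begin{remark}
There are $n^{O(f)}$ failure sets. So with $O(f\log n)$ copies, the oracle is
correct for all of them simultaneously with high probability. This multiplies
the space and time bounds by $f$.
\end{remark}

\section{Vertex-Failure Approximate Distance Labeling Schemes}

\begin{theorem}\label{thm:label}
In randomized polynomial time one can assign labels of $\Ot(f^3n^{1/k})$ bits
to the vertices and edges of $G$ with the following property. Let $\Phi$ be a
set of at most $f$ vertices and edges. From the labels of $s$, $t$ and the
elements of $\Phi$, one can compute in time $\Ot(f^4n^{1/k})$ a value that is
at least $\dist_{G'}(s,t)$. For each fixed $\Phi$, with probability at least
$1-n^{-10}$, this value is at most $O(k)\cdot\dist_{G'}(s,t)$ for all $s,t$.
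\end{theorem}

We use the building blocks of the oracle. Fans and tables are now stored route
by route. A stored route consists of its source, its target, the DFS interval
of the source, and a flag telling whether the target is solid for the relevant
type. This takes $O(\log n)$ bits.

\subsection{The Labels}

The \emph{profile} of a vertex $a$ contains its identifier, its level, the
edges it keeps, its solid flags, its cluster and core memberships, its fans,
and the tables of $(a,C)$ for all clusters $C\ni a$. It has $\Ot(fK\omega)$
bits. The label of a vertex $x$ contains:
\begin{enumerate}
\item the profile of $x$, the value $\load(x)$, and all lists of $x$ with their
intervals;
\item for each entry $a$ of a level list of $x$, the profile of $a$ and the
tables of $(a,C)$ for all $C\ni x$;
\item the tables of all pairs of clusters that both contain $x$;
\item if $\load(x)\le K/8$, all nonzero values $\load_v(x)$, and the profile of
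each $v$ with $\load_v(x)\ge4\,\load(x)/K>0$.
\end{enumerate}
The label of an edge consists of the labels of its endpoints.

Item 2 has $\Ot(fK^2\omega)$ bits, and item 3 has $\Ot(fK^2\omega^2)$ bits.
Item 4 contains at most $K^2$ values and at most $K/4$ profiles. So a label has
$\Ot(f^3\omega^4)$ bits.

\subsection{Proof of Theorem~\ref{thm:label}}

The decoder has the labels of $F\cup\{s,t\}$. If $\load(F)>K/8$, it returns
$\infty$. Otherwise it computes $D$ from item 4. It takes $X$ to be the set of
alive vertices whose profiles it has read, so that $s,t\in X$.

We check that this set $X$ meets the requirements of Section~\ref{sec:Q}. By
items 1 and 2, it contains the alive vertices of $F$ and the alive entries of
the level lists of the vertices of $F$. Let $v\in D\setminus F$. Then
\[
\sum_{x\in F}\load_v(x)\ \ge\ \frac12\ \ge\ \frac4K\sum_{x\in F}\load(x).
\]
So some $x\in F$ has $\load_v(x)\ge4\,\load(x)/K>0$, and its label contains the
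profile of $v$.

The links (L1), (L2) and (L3) need only the profiles of explicit vertices. The
tables of the three kinds of examined pairs are in the profiles, in item 2, and
in item 3, respectively. The damage test needs only item 1. So the decoder can
build $Q$ and return $\dist_Q(s,t)$, in time nearly linear in the total size of
the labels. By Lemma~\ref{lem:sound}, it never underestimates. By
Lemma~\ref{lem:explicit}, its approximation is $O(k)$ when $\load(F)\le K/8$
and the fixed shortest paths are light. As in Section~\ref{sec:proof}, take
$O(\log n)$ independent copies and replace $k$ by $4k$.\qed

\appendix
\section{Optimality of the Space Bound}\label{app:lower}

The following is the construction of \cite{BDPV18}, applied to random graphs of
large girth so that no conjecture is needed.

\begin{proposition}
Let $\alpha\ge1$ be an integer and $1\le f\le n/4$. An oracle for $f$ vertex
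failures that answers each query with approximation $\alpha$, with probability
at least $1-n^{-3}$, needs $\Omega(fn(n/f)^{1/(\alpha+1)})$ bits in the worst
case.
\end{proposition}
\begin{proof}
Let $g=\alpha+1$, $q=\lfloor f/2\rfloor+1$ and $N=\lfloor n/q\rfloor$. Take a
random $N$-vertex graph with edge probability $N^{1/g-1}/4$. In expectation it
has at least $N^{1+1/g}/16$ edges and at most $N/288$ cycles of length at most
$g$. Deleting one edge from each such cycle shows that there is a graph $G_0$
with girth greater than $g$ and $m_0=\Omega(N^{1+1/g})$ edges.

Replace each vertex of $G_0$ by $q$ copies, and each edge $uv$ by an arbitrary
set of edges between the copies of $u$ and the copies of $v$. This gives
$2^{q^2m_0}$ graphs. Choose one copy of $u$ and one copy of $v$, and fail the
other $2(q-1)\le f$ copies of these two vertices. If the chosen copies are
adjacent, their distance is $1$. Otherwise every path between them projects to
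a $u$--$v$ walk in $G_0$ that avoids the edge $uv$, so their distance exceeds
$\alpha$. Thus at most $n^2$ queries recover the whole graph, with probability
at least $1/2$. The oracle therefore needs $\Omega(q^2m_0)$ bits.
\end{proof}

For vertex failures, we obtain the matching space bound $\Ot(fn(n/f)^{1/k})$
with approximation $O(k)$ for every $f$. If $f\le\sqrt n$, use
Theorem~\ref{thm:oracle} with $2k$ in place of $k$. If $f>\sqrt n$, store a
vertex-fault-tolerant $(2k-1)$-spanner with $\Ot(f^{1-1/k}n^{1+1/k})$ edges,
which can be computed in randomized polynomial time \cite{Par22}. On an update,
apply Theorem~\ref{thm:apsp} to the surviving spanner. This takes
$\Ot(n^2)\le\Ot(f^4)$ time, and each query is then a table lookup.

\end{document}
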